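# Linear programming is the limit of efficient $\ell_q$ minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<q<1$, $\ell_q$ minimization recovers sparse vectors under weaker conditions than $\ell_1$ minimization. We show that, in the worst case, no efficient algorithm realizes this advantage. Linear programming recovers every $k$-sparse vector when the restricted condition number of order $tk$ is below $t-1$. We prove that recovery is NP-hard, under randomized reductions, when this number is at most $t^{1+\delta}$. We also prove that $\ell_q$ minimization with $N$ terms is NP-hard to approximate within $N^{1-q-\delta}$, while linear programming achieves $N^{1-q}$. The same reduction proves the Axiotis–Sviridenko conjecture assuming only $\mathrm P\ne\mathrm{NP}$, and gives hardness of the Euclidean unique shortest vector problem at factor $n^{1/2-\delta}$.

## 1. Introduction

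Write $\|x\|_q^q=\sum_i|x_i|^q$, with $0^0=0$. We consider the problems

$$\min_x\|\max\{b-Ax,0\}\|_q^q,\tag{P1}$$
$$\min_x\{\|x\|_q^q:Ax=b\},\tag{P2}$$
$$\min_x\|Ax-b\|_2^2+\|x\|_q^q.\tag{P3}$$

Liu, Ma, Dai and Zhang [1] proved that (P1) is strongly NP-hard for $0<q<1$. They also gave a method that finds an $\epsilon$-KKT point, over any polyhedron, in $O(\epsilon^{q-4})$ iterations.

These problems are studied because their global minimizers are better than those for $q=1$. Let $\kappa_s(A)$ be the ratio of the largest to the smallest value of $\|Av\|_2^2$ over $s$-sparse unit vectors $v$. This is the scale-free form of the restricted isometry constant. For $0<q\le1$ and an integer $t>2$, Chartrand [2] showed that if

$$\kappa_{tk}(A)<(t-1)^{2/q-1},\tag{1}$$

then every $k$-sparse $x$ is the unique solution of (P2) with $b=Ax$. For $q=1$ the sharp threshold is $(\sqrt t+\sqrt{t-1})^2$ [3]. So linear programming tolerates a condition number of order $t$, while $\ell_q$ minimization tolerates order $t^{2/q-1}$.

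Can an efficient algorithm obtain any of this gain in the exponent? Can it at least find a much better $\ell_q$ value than linear programming does? We answer both questions negatively.

### 1.1 Results

**Theorem 1 (recovery).** Fix $\delta>0$. Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm recovers a $k$-sparse $x$ from $(A,Ax,k,t)$ under the promise $\kappa_{tk}(A)\le t^{1+\delta}$. For each fixed $q\in(0,1)$, the same holds under the promise (1). Both statements hold even if $x$ is a $0/1$ vector and $A$ is a $0/{\pm1}$ matrix with at most three nonzeros per row.

**Theorem 2 (approximation).** Fix $0\le q<1$ and $0<\delta<1-q$. Let $N$ be the number of $q$-th power terms in the objective. Each of (P1), (P2) and (P3) is NP-hard to approximate within $N^{1-q-\delta}$. For (P1), over any polyhedron, and for (P2), linear programming achieves the factor $N^{1-q}$.

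**Theorem 3.** Fix $0<\delta<1/2$.

1. Let $A$ have full column rank, and let $\kappa$ be the condition number of $A^TA$. Given $A,b,k$ and an inverse-polynomial $\eta>0$, it is NP-hard to find an $O(k\kappa^{1-\delta})$-sparse $x$ with $\|Ax-b\|_2^2\le\min_{\|z\|_0\le k}\|Az-b\|_2^2+\eta$.
2. Unless $\mathrm{NP}=\mathrm{RP}$, neither of the following problems on Euclidean lattices of rank $n$ has a randomized polynomial-time algorithm: finding a shortest vector when $\lambda_2>n^{1/2-\delta}\lambda_1$, and decoding a target within distance $\lambda_1/n^{1/2-\delta}$ of the lattice.

All three theorems follow from one reduction.

**Theorem 4.** Fix a rational $0<\varepsilon<1/10$. A deterministic polynomial-time algorithm maps a Boolean circuit $C$ to a matrix $A\in\{0,\pm1\}^{M\times N}$, where $M\le2N$ and $N$ is at least the size of $C$. Each row has at most three nonzeros, and each column has at most $N^\varepsilon$. Put
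$$b=(0,\dots,0,1)^T,\qquad k=\lfloor N^\varepsilon\rfloor,\qquad s=\lceil N^{1-\varepsilon}\rceil.$$

- **(a)** If $C$ is satisfiable, then $Ax=b$ for some $k$-sparse $x\in\{0,1\}^N$.
- **(b)** If $C$ has at most one satisfying input, then $\|Av\|_1\ge N^{-\varepsilon}\|v\|_1$ for every $s$-sparse $v\in\mathbb R^N$.
- **(c)** If $C$ is unsatisfiable, then $\|Av-b\|_1\ge N^{-\varepsilon}$ for every $s$-sparse $v\in\mathbb R^N$.

These are worst-case results, and $t$ grows polynomially with $N$ in the hard instances. We claim nothing about random matrices or constant $t$.

### 1.2 Previous results

*Approximation.* For $0<q<1$, strong NP-hardness of (P1), (P2) and (P3) was proved in [1], [4] and [5], respectively. Hardness with additive error for penalized problems is in [6]. For $q=0$, almost-polynomial factors were known [7, 8]. Hair and Sahai [9] recently obtained the factor $N^{1-\delta}$ for the sparsest nonzero kernel vector over every field. The case $q=0$ of Theorem 2 is essentially theirs, and the new range is $0<q<1$.

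*Recovery.* Checking the restricted isometry or null space property is hard [10], but that is a different problem from decoding when the property holds. Kudria and Luo [11] proved hardness of unique decoding over finite fields. I know of no earlier NP-hardness result for noiseless recovery under (1).

*Sparse least squares.* Axiotis and Sviridenko [12] achieve sparsity $O(k\kappa)$ and conjectured that the exponent of $\kappa$ cannot be improved. Lin, Mirrokni and Woodruff [13] proved this, with constant $\kappa$, under a Small-Set Expansion Hypothesis. Theorem 3(1) removes that hypothesis, with $\kappa$ growing.

*Lattices.* The two Euclidean problems in Theorem 3(2) were known to be hard for constant factors [11]. The factor $n^{1/2-\delta}$ was known for the shortest vector problem without the uniqueness promise [9].

### 1.3 Method and credit

We use signed tables of local polynomial data, composed recursively, as in Dinur, Kindler, Raz and Safra [14]. We control cancellation with the derivative argument of Kalev and Ta-Shma [15]. Hair and Sahai [9] already combine that argument with signed tables on coordinate planes. Their stated theorems exclude sparse or short vectors in unsatisfiable instances.

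We need two further properties. For $q>0$, approximately sparse vectors must be excluded too. For recovery, the kernel must be controlled in satisfiable instances. Theorem 5 below gives both: every integer vector of small norm is close to an integer combination of true solutions, with error *linear* in its residual.

We also use interpolation and summation checks from [16, 17], and a norm-decreasing argument in the style of [18, 19].

## 2. Theorems 1–3 follow from Theorem 4

Take $\varepsilon$ small in terms of $\delta$ and $q$, and pad $C$ so that $N$ is large. The row and column bounds give $\|A\|_2^2\le3N^\varepsilon$. Also, $\|u\|_2^2\ge\|u\|_1^2/(2N)$ for all $u\in\mathbb R^M$.

**Proof of Theorem 1.** Put $t=\lfloor s/k\rfloor\ge N^{1-2\varepsilon}/2$. If $C$ has exactly one satisfying input, then (b) gives
$$\kappa_{tk}(A)\le6N^{1+3\varepsilon}\le t^{1+\delta}.$$
If $1+\delta<2/q-1$, this implies (1), since $t$ is large.

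Run the supposed algorithm on $(A,b,k,t)$, and accept if it returns a $k$-sparse solution of $Ax=b$ within its time bound. By (a), uniquely satisfiable circuits are accepted with good probability. By (c), unsatisfiable circuits are never accepted. The Valiant–Vazirani theorem [20] says that such a procedure implies $\mathrm{NP}=\mathrm{RP}$. ∎

**Proof of Theorem 2.** If $C$ is satisfiable, (P2) has value at most $N^\varepsilon$. Suppose $C$ is unsatisfiable and $\|Av-b\|_1\le N^{-\varepsilon}/2$. Let $v'$ be $v$ with its $s$ entries of largest magnitude set to zero. Applying (c) to $v-v'$ gives $\|Av'\|_1\ge N^{-\varepsilon}/2$, so $\|v'\|_1\ge N^{-2\varepsilon}/2$.

For $q>0$, each entry of $v'$ has magnitude at most $s^{-1/q}\|v\|_q$. Hence $\|v'\|_1\le s^{1-1/q}\|v\|_q$, and
$$\|v\|_q^q\ge s^{1-q}\|v'\|_1^q\ge\tfrac12N^{1-q-2\varepsilon}.$$
For $q=0$ this holds because $v'\ne0$. This proves the claim for (P2).

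For (P3), multiply $A$ and $b$ by $N^2$. Any $v$ whose original residual has $\ell_1$ norm above $N^{-\varepsilon}/2$ then costs at least $N$.

For (P1), we may assume that $Av=b$ is consistent, since otherwise $C$ is unsatisfiable. Parametrize its solutions affinely, and use $|v_i|^q=\max\{v_i,0\}^q+\max\{-v_i,0\}^q$. This gives an instance with $2N$ terms and the same value as (P2).

For the upper bound, let $r$ and $r^*$ be the vectors inside the norm at an $\ell_1$ optimum and at any feasible point, respectively. Then
$$\|r\|_q^q\le N^{1-q}\|r\|_1^q\le N^{1-q}\|r^*\|_1^q\le N^{1-q}\|r^*\|_q^q.\qquad∎$$

**Proof of Theorem 3.** (1) As in [13], add a ridge term: append the rows $\tau I$ with right-hand side zero, where $\tau=1/\lceil N^{1/2+2\varepsilon}\rceil$. Then $\kappa=O(N^{1+5\varepsilon})$, so the permitted sparsity $O(k\kappa^{1-\delta})$ is at most $s$. If $C$ is satisfiable, the $k$-sparse optimum is at most $\tau^2k\le N^{-1-3\varepsilon}$. Otherwise, by (c), every $s$-sparse vector costs at least $N^{-1-2\varepsilon}/2$. Take $\eta=N^{-2}$.

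(2) Let $C$ have exactly one satisfying input, and let $x$ be as in (a). Consider the lattice $\{v\in\mathbb Z^N:Av\in\mathbb Zb\}$. If $Av=jb$ and $v\ne jx$, then (b) shows that $v-jx$ has more than $s$ nonzeros. So $\|v\|_2>\sqrt{s-k}$, while $\|x\|_2\le\sqrt k$.

For decoding, use the lattice $\ker A\cap\mathbb Z^N$, which has $\lambda_1>\sqrt s$. Take as target any integer solution $v_0$ of $Av_0=b$. It lies within $\sqrt k$ of the lattice point $v_0-x$.

Both ranks are at most $N$, and the bases and $v_0$ are computable in polynomial time. Either algorithm would reveal $x$, and we conclude as in Theorem 1. ∎

## 3. Networks

From now on $\|\cdot\|$ is the $\ell_1$ norm. A *table* on a finite set $E$ is a vector $z\in\mathbb Z^E$. A map $\pi:E\to E'$ acts on tables by $(\pi z)(w')=\sum_{\pi(w)=w'}z(w)$. This action does not increase the norm.

A *network* is a finite multigraph without loops or isolated vertices, with the following data.

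- Each vertex $u$ has a finite label set $E_u$.
- Each edge $uv$, called a *link*, has maps $\pi$ on $E_u$ and $\pi'$ on $E_v$ with a common codomain.

A *weighting* $z=(z_u)$ consists of one table per vertex. Its residual $\partial z$ is the list of the tables $\pi z_u-\pi'z_v$, one per link. A *solution* chooses one label per vertex so that the two maps agree on every link. We identify a solution with its $0/1$ weighting.

Our networks have a designated solution $x^\sigma$ for each satisfying input $\sigma$ of $C$. Given a prime $p$, call the network *$K$-sound* if every weighting $z$ with $K\|z\|\le p$ lies within distance $K\|\partial z\|$ of an integer combination of the $x^\sigma$.

**Theorem 5.** Fix $\gamma>0$. From $C$ one can compute in polynomial time a prime $p$, at least the size of $C$, and an explicit $p^\gamma$-sound network. It has at most $p^\gamma$ links, and each label set has size at most $p^{1+\gamma}$.

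**Proof of Theorem 4 from Theorem 5.** Assume $p$ is large. Write $\lesssim$ for an inequality up to a factor $p^{O(\gamma)}$, with an absolute implied constant.

*Integer vectors.* Fix a vertex $u_0$. Let $Bz$ consist of $\partial z$ followed by the sum of the entries of $z_{u_0}$. Discard the zero rows of $\partial$. Let $z$ be an integer vector with $\|z\|\le p^{1-\gamma}$.

If $C$ is unsatisfiable, soundness gives $\|z\|\lesssim\|\partial z\|$. If $C$ has exactly one satisfying input, then $z=jx^\sigma+z'$ with $\|z'\|\lesssim\|\partial z\|$. The last row of $B$ gives $|j|\le\|Bz\|+\|z'\|$. Hence $\|z\|\lesssim\|Bz\|$.

*Real vectors.* Let $z\neq0$ be real and $s_0$-sparse. Scale it to have norm $p^{1-\gamma}$, and round its entries toward zero. This changes $z$ by at most $s_0$ and $Bz$ by at most $(p^\gamma+1)s_0$. Take $s_0=\lfloor p^{1-c\gamma}\rfloor$ with $c$ a large absolute constant. The rounding errors then contribute at most $\|z\|/2$ to either inequality above. So both inequalities hold for all real $s_0$-sparse vectors.

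*Short rows.* Each row of $B$ is a difference of two possibly empty sums, each over labels of a single vertex. Compute each sum by a balanced binary tree. For each internal node, introduce a variable and the equation "node minus its two children equals zero". Replace the original row by the difference of the two roots. Call the resulting matrix $A$. Put the row coming from the last row of $B$ last, and let $A_0$ consist of the other rows.

Let $\operatorname{ext}z$ be $z$ together with its correct partial sums. The trees have depth $O(\log p)$, so $\|\operatorname{ext}z\|\lesssim\|z\|$. The vector $\operatorname{ext}x^\sigma$ is a $0/1$ solution of $Ax=b$ with $p^{O(\gamma)}$ ones.

Now let $v$ be any vector, with original part $z$. The error at a tree node is the sum of the residuals in its subtree. Therefore
$$\|v-\operatorname{ext}z\|\lesssim\|A_0v\|,\qquad\|\partial z\|\le\|A_0v\|,\qquad\|Bz\|\le\|Av\|.$$
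Let $v$ be $s_0$-sparse. If $C$ has at most one satisfying input, we get $\|v\|\lesssim\|Av\|$. If it has none, we get $\|v\|\lesssim\|A_0v\|\le\|Av-b\|$. In that case the last row gives $1\le\|Av-b\|+\|v\|\lesssim\|Av-b\|$.

Finally, add variables with equations $v_i=0$ until $N\ge p$ and $M\le2N$. Then $N\le p^{1+O(\gamma)}$, and each column has at most $p^\gamma+2$ nonzeros. Take $\gamma$ small in terms of $\varepsilon$. ∎

The rest of the paper proves Theorem 5.

## 4. Maps that separate small sets

Call a table or weighting *small* if its norm is at most $p$. A family of surjections $(\rho_y)_{y\in U}$ defined on $E$ is *$\theta$-separating* if
$$\mathbb E_y|\rho_y(T)|\ge(1-\theta)|T|\qquad\text{for all }T\subseteq E\text{ with }|T|\le p.$$
All averages are uniform. The next lemma is the argument of [15], applied to vector-valued polynomials.

**Lemma 6.** Let $\ell$ be a prime, $V$ a nonzero finite-dimensional $\mathbb F_\ell$-space, and $U\subseteq\mathbb F_\ell$. Suppose $r\le d\le\ell$, $h\le\ell$ and $h^{r-1}>prd$. On the polynomials in $V[X]$ of degree less than $d$, the maps $f\mapsto f\bmod(X-y)^r$, $y\in U$, are $(rhd/|U|)$-separating.

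*Proof.* Identify $V$ with an extension field of $\mathbb F_\ell$, and put $\Delta=rhd$. We show that each nonempty $T$ with $|T|\le p$ has a member that collides with another member for at most $\Delta$ values of $y$. Removing such members one at a time gives $\sum_y(|T|-|\rho_yT|)\le\Delta|T|$, as required.

For $Q\in V[Y_0,\dots,Y_{r-1}]$ with individual degrees below $h$, put $Q[f]=Q(f,f',\dots,f^{(r-1)})$. This has degree below $\Delta$. Since $h^r>p\Delta$, some nonzero $Q$ has $Q[f]=0$ for all $f\in T$. Choose one of least total degree. It is nonconstant.

Let $Y_j$ be the variable of largest index occurring in $Q$, and put $R=\partial Q/\partial Y_j$. Then $R\ne0$ because $h\le\ell$. By minimality, $R[f]\ne0$ for some $f\in T$.

Let $y$ not be a root of $R[f]$. Suppose that $g\in T\setminus\{f\}$ and that $g-f$ vanishes at $y$ to order $e\ge r$. Since $e<\ell$, the difference $g^{(i)}-f^{(i)}$ has order exactly $e-i\ge1$ for each $i\le j$. Expand $Q[g]-Q[f]$ in these differences. The term $R[f]\,(g^{(j)}-f^{(j)})$ has order exactly $e-j$, and every other term has larger order. This contradicts $Q[g]=Q[f]=0$. ∎

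Given a table $z$, choose in each fibre of $\rho_y$ one label maximizing $|z(\cdot)|$, and call it *$z$-heaviest*. Let $\sigma_y$ send each image point to the chosen label above it. Let $\operatorname{loss}_y(z)$ be the norm of $z$ on the labels not chosen. Write $z^+$ for the positive part of $z$.

**Lemma 7.** For a $\theta$-separating family and a small table $z$, we have $\mathbb E_y\operatorname{loss}_y(z)\le\theta\|z\|$. Moreover,
$$\|\sigma_y\rho_yz-z\|\le2\operatorname{loss}_y(z),\qquad\|\rho_y(z^+)-(\rho_yz)^+\|\le\operatorname{loss}_y(z).$$
In particular, $\mathbb E_y\|\rho_yz\|\ge(1-2\theta)\|z\|$.

*Proof.* With $T_j=\{w:|z(w)|\ge j\}$, we have $\operatorname{loss}_y(z)=\sum_{j\ge1}(|T_j|-|\rho_yT_j|)$. This gives the first claim. The map $\sigma_y\rho_y$ moves only labels that were not chosen, which gives the second. A fibre with positive mass $P$ and negative mass $P'$ contributes $\min(P,P')$ to $\|\rho_y(z^+)-(\rho_yz)^+\|$, and contributes at least that much to the loss. The last claim follows from the first two. ∎

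## 5. Gluing tables on a grid

A *face* of $U^\nu$ fixes some coordinates and leaves the others free. Lines, planes and hyperplanes are faces with $1$, $2$ and $\nu-1$ free coordinates. A *grid* assigns labels to faces, with surjective restriction maps $f\mapsto f|_F$ that compose consistently. The labels of $U^\nu$ itself are called *global*. We use two kinds of grid, each with parameters $r\le d$.

**Polynomial grids.** Here $U\subseteq\mathbb F_p$. A global label is a vector-valued polynomial over $\mathbb F_p$ in $X_1,\dots,X_\nu$, with individual degrees below $d$. Fixing coordinate $i$ to $y$ reduces the label modulo $(X_i-y)^r$.

**Additive grids.** Let $\ell$ be a prime, and put $U=\{*\}\cup(\{0,\dots,r\}\times\mathbb F_\ell)$. A global label is a tuple $(\alpha;\beta_1,\dots,\beta_\nu)$. Here $\alpha\in\mathbb F_\ell^{r+1}$, and each $\beta_i\in\mathbb F_\ell[X]$ has degree below $d-r$. Fixing coordinate $i$ to $u\in U$ adds $M_u\beta_i$ to $\alpha$ and deletes $\beta_i$. We set $M_*=0$. The vector $M_{(j,y)}\beta$ is the coefficient vector of $X^r\beta\bmod(X-y)^r$, with a zero inserted in position $j$.

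Each face of a grid is a grid of the same kind. Call a grid *$\theta$-separating* if, for each face and each free coordinate, the restrictions fixing that coordinate are $\theta$-separating.

Suppose $h$ satisfies the hypotheses of Lemma 6, with $\ell=p$ in the polynomial case. Then a polynomial grid is $(rhd/|U|)$-separating: absorb the other variables into $V$.

An additive grid is $(2rhd/\ell)$-separating. To see this, fix $j$ and regard the other $r$ entries of $\alpha$ as a polynomial $\alpha'$ of degree below $r$. Fixing coordinate $i$ to $(j,y)$ reduces $\alpha'+X^r\beta_i$ modulo $(X-y)^r$ and keeps the rest of the label. Partition $T$ according to that rest and apply Lemma 6. The value $*$ adds at most $1/|U|$ to $\theta$.

In this section, put $D=|U|$ and assume that the grid is $\theta$-separating, with
$$1/D\le\theta\le10^{-5}/d,\qquad4\nu\theta\le1.\tag{2}$$
Let $\xi$ be a small table on a face, and obtain $F$ by fixing prescribed free coordinates at random. Iterating Lemma 7 gives
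$$\mathbb E_F\|\xi|_F\|\ge(1-2\nu\theta)\|\xi\|\ge\|\xi\|/2.\tag{3}$$

**Lemma 8.** Let $\nu\ge3$. Let $z=(z_H)$ be a family of tables, of total norm at most $p$, on the $3D$ hyperplanes that fix one of the first three coordinates. Put
$$I(z)=\sum\big\|z_H|_{H\cap H'}-z_{H'}|_{H\cap H'}\big\|,$$
summed over unordered nonparallel pairs. Then some global table $\mu$ satisfies $\|\mu\|\le\|z\|$ and $\sum_H\|z_H-\mu|_H\|\le I(z)$.

*Proof.* We show that if $I(z)<\|z\|$, then adding or subtracting the restrictions of one global label decreases $\|z\|$. This operation leaves $I(z)$ unchanged. Since norms are integers, after at most $\|z\|$ operations the remainder has norm at most $I(z)$, which proves the lemma.

*Step 1: positive parts.* Let $a,b,c$ be independent uniform values of the first three coordinates. We use the same letters for the corresponding hyperplanes and restrictions. Let $u_a,v_b,w_c$ be the positive parts of their tables. After negating $z$ if necessary,
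$$W:=\mathbb E(\|u_a\|+\|v_b\|+\|w_c\|)\ge\|z\|/(2D)>0.$$
Put $\tau=4\theta W$. By Lemma 7 and (2),
$$\mathbb E\big\|u_a|_b-v_b|_a\big\|\le I(z)/D^2+\theta\|z\|/D\le\tau.\tag{4}$$
The same holds for the other two pairs of directions. Restriction preserves the norm of a nonnegative table, so $\mathbb E\|w_c\|\ge(W-2\tau)/3\ge W/4$.

*Step 2: following one label.* Let $\phi$ be a label on hyperplane $c$. Let $g_a$ be the $u_a$-heaviest label satisfying $g_a|_c=\phi|_a$. Let $g'_b$ be the $v_b$-heaviest label satisfying $g'_b|_c=\phi|_b$.

By Lemma 7, the image of $w_c$ under $\phi\mapsto g_a$ differs from $u_a$ by at most
$$\big\|w_c|_a-u_a|_c\big\|+2\operatorname{loss}_c(u_a).$$
This has mean at most $3\tau$. The same holds for $\phi\mapsto g'_b$ and $v_b$.

Give $\phi$ weight $w_c(\phi)$ and average over $a,b,c$. We obtain the following bounds.

| Event | Weight at most |
|---|---|
| $u_a(g_a)=0$ | $3\tau$ |
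| $v_b(g'_b)=0$ | $3\tau$ |
| $g_a\vert_b$ is not $(u_a\vert_b)$-heaviest for restriction to $c$ | $4\tau$ |
| $g'_b\vert_a$ is not $(u_a\vert_b)$-heaviest for restriction to $c$ | $5\tau$ |

The last two rows use $\mathbb E\operatorname{loss}_c(u_a|_b)\le\tau$, and the last row also uses (4).

Call $(a,b)$ *good* if none of these events occurs. The labels $g_a|_b$ and $g'_b|_a$ have the same restriction to $c$, namely $\phi|_{a,b}$. So they are equal whenever $(a,b)$ is good. By averaging, we can fix $(c,\phi)$ so that the fraction of bad pairs is at most
$$\frac{15\tau}{W/4}=240\theta\le\frac1{100d}.$$

*Step 3: a global label.* Let $S$ be the set of $a$ that are bad with at most a $1/(10d)$ fraction of the values $b$. Then $|S|\ge0.9D$. Choose distinct $a_1,\dots,a_d\in S$, and let $S'$ be the set of $b$ that are good with all of them. Then $|S'|\ge0.9D$. Each $a\in S$ is good with at least $0.8D\ge d$ members of $S'$.

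We claim that some global label $f$ has $f|_a=g_a$ for all $a\in S$, and $f|_b=g'_b$ for all $b\in S'$.

In a polynomial grid, a univariate polynomial of degree below $d$ is determined by its residues at $a_1,\dots,a_d$. Take a linear left inverse of this residue map. Apply it in the first variable to $(g_{a_1},\dots,g_{a_d})$, and call the result $f$. This operation commutes with restriction in the second variable, so $f|_b=g'_b$ for $b\in S'$. For $a\in S$, the labels $f|_a$ and $g_a$ now agree at $d$ values of $b$, so they are equal.

In an additive grid, the two labels of a good pair have the same component $\beta_3$. So all $g_a$ with $a\in S$ and all $g'_b$ with $b\in S'$ share one value of $\beta_3$. Let $f$ have this $\beta_3$ and satisfy $f|_c=\phi$. A label with free third coordinate is determined by $\beta_3$ and its restriction to $c$. This proves the claim.

Thus $z_H(f|_H)\ge1$ on at least $1.8D$ of the $3D$ hyperplanes. Subtracting the restrictions of $f$ decreases $\|z\|$ by at least $1.8D-1.2D>0$. ∎

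Now give each plane $F$ a set $E_F$ of *allowed* labels. The *plane network* has the planes as vertices and the sets $E_F$ as label sets. Two planes meeting in a line are linked by their restrictions to that line.

**Proposition 9.** Let $\nu\ge3$, and let $\mathcal V$ be a set of global labels. Suppose that each $f\in\mathcal V$ restricts to an allowed label on every plane. Suppose that each $f\notin\mathcal V$ restricts to a forbidden label on at least a $4\nu\theta$ fraction of the planes.

There is a constant $c$, depending only on $\nu$, with the following property. For every weighting $z$ of the plane network with $D^c\|z\|\le p$, some table $\mu$ on $\mathcal V$ satisfies
$$\|\mu\|\le D^c\|z\|,\qquad\sum_F\|z_F-\mu|_F\|\le D^c\|\partial z\|.$$

*Proof.* Here $\lesssim$ hides a power of $D$ depending only on $\nu$. All tables below are small if $c$ is large enough.

We first find $\mu$ without the support condition, by induction on $\nu$. The case $\nu=3$ is Lemma 8. For $\nu\ge4$, apply the induction hypothesis inside each hyperplane $H$ that fixes one of the first three coordinates. This gives tables $\mu_H$ with $\|\mu_H\|\lesssim\|z\|$, and with $\|z_F-\mu_H|_F\|\lesssim\|\partial z\|$ for all planes $F\subseteq H$.

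For nonparallel $H,H'$, let $\xi$ be the difference of the restrictions of $\mu_H$ and $\mu_{H'}$ to $H\cap H'$. By (3), some plane $F\subseteq H\cap H'$ satisfies
$$\|\xi\|\le2\|\xi|_F\|\le2\|\mu_H|_F-z_F\|+2\|z_F-\mu_{H'}|_F\|\lesssim\|\partial z\|.$$
Apply Lemma 8 to the family $(\mu_H)$. Every plane lies in one of these hyperplanes, so the resulting $\mu$ satisfies both bounds.

Let $\mu'$ be the part of $\mu$ outside $\mathcal V$. For a random plane $F$, the mean norm of $\mu'|_F$ is at least $(1-2\nu\theta)\|\mu'\|$, by (3). Its mean norm on allowed labels is at most $(1-4\nu\theta)\|\mu'\|$. On forbidden labels, $\mu'|_F$ equals $\mu|_F-z_F$. Therefore
$$2\nu\theta\|\mu'\|\le\mathbb E_F\|\mu|_F-z_F\|.$$
Since $\theta\ge1/D$, we get $\|\mu'\|\lesssim\|\partial z\|$. Replace $\mu$ by $\mu-\mu'$. ∎

## 6. Shrinking the labels

A network is *linear of width $m$* if its link maps are affine maps $\mathbb F_p^m\to\mathbb F_p^m$, and each label set has the form
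$$E=\{w\in\mathbb F_p^m:\Lambda w=0,\ \lambda(w)\in\{0,1\}\}\tag{5}$$
with $\Lambda$ and $\lambda$ affine. By elimination, we may assume that $\Lambda$ has $m$ coordinates. The width can be increased by adding coordinates constrained to be zero. Such a network is stored by its coefficients, without listing its labels.

An *$L$-gadget family* for width $m$ has two parts. The first is a list of at most $L$ *fingerprint* maps $c_y$ on $\mathbb F_p^m$. The second assigns a network, called a *gadget*, to each set $E$ of the form (5) and each affine $\pi:\mathbb F_p^m\to\mathbb F_p^m$. The gadget has at most $L$ vertices, at most $L$ links, and a solution $\operatorname{enc}(w)$ for each $w\in E$. We extend $\operatorname{enc}$ linearly to tables and require the following.

- **(G1)** Every small table $\xi$ on $\mathbb F_p^m$ satisfies $\|\xi\|\le2\sum_y\|c_y\xi\|$.
- **(G2)** For each $y$, the gadget has an input vertex and an output vertex, each with a reading map on its labels. On the labels of $\operatorname{enc}(w)$, these maps return $c_y(w)$ and $c_y(\pi w)$, respectively.
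- **(G3)** For each weighting $z$ with $L\|z\|\le p$, some table $\mu$ on $E$ satisfies $\|\mu\|\le L\|z\|$ and $\|z-\operatorname{enc}\mu\|\le L\|\partial z\|$.

**Lemma 10 (composition).** Suppose a linear network of width $m$ is $K$-sound, with $S$ links and maximum degree $B$. An $L$-gadget family turns it into a $17KB^2L^3$-sound network with at most $5LS$ links and maximum degree at most $4L$. Its label sets and maps are those of the gadgets, together with the reading maps.

*Proof.* An *end* $e$ is a vertex $u$ together with an incident link. Let $\pi_e$ be the link's map on $E_u$, and give $e$ a copy of the gadget for $(E_u,\pi_e)$. Order the ends at each vertex. For every $y$, use the reading maps to link

- the input vertices of consecutive ends at the same old vertex, and
- the output vertices of the two ends of each old link.

The size bounds follow. Encoding the old designated solutions gives the new ones.

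Let $z'$ be a new weighting with $17KB^2L^3\|z'\|\le p$, and put $\eta=\|\partial z'\|$. By (G3) there are tables $\mu_e$ with $\sum_e\|\mu_e\|\le L\|z'\|$. Their errors $\epsilon_e=\|z'_e-\operatorname{enc}\mu_e\|$ sum to at most $L\eta$.

For consecutive ends $e,e'$, let $\eta_{ee'}$ be the norm of the residual on the links joining their gadgets. By (G1) and (G2),
$$\|\mu_e-\mu_{e'}\|\le2\eta_{ee'}+2L(\epsilon_e+\epsilon_{e'}).$$
For the two ends of an old link, the same bound holds for $\|\pi_e\mu_e-\pi_{e'}\mu_{e'}\|$. Each end occurs in at most three comparisons. So all these discrepancies sum to at most $\eta':=8L^2\eta$.

Let $z_u$ be the table $\mu_e$ of the first end at $u$, and write $u(e)$ for the vertex of an end $e$. The triangle inequality gives
$$\sum_e\|\mu_e-z_{u(e)}\|\le(B-1)\eta',\qquad\|\partial z\|\le B\eta'.$$
Also $K\|z\|\le p$. So $z$ is within $KB\eta'$ of an integer combination of the old designated solutions. The map $\operatorname{enc}$ multiplies norms by at most $L$. Hence the distance from $z'$ to the corresponding new combination is at most
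$$L\eta+L(B\eta'+KB^2\eta')\le17KB^2L^3\eta.\qquad∎$$

The first gadget family takes the square root of the width.

**Lemma 11.** Let $m$ exceed a suitable absolute constant, let $p\ge4m^2$, and put $r=\lceil m^{1/100}\rceil$. There is an $L$-gadget family for width $m$ with $L=(mp^{1/r})^{O(1)}$. Its gadgets and reading maps are linear of width $\lfloor\sqrt m\rfloor$. Each gadget is computable in time polynomial in $L$ and $\log p$.

*Proof.* Put
$$d=2\lceil m^{1/5}\rceil,\qquad h=2rd\lceil p^{2/r}\rceil,\qquad D=m\lceil p^{2/r}\rceil.$$
Then $r\le d\le h\le D\le p$ and $h^{r-1}>prd$. Use a polynomial grid with $U=\{0,\dots,D-1\}$ and ten variables, $X=(X_1,\dots,X_5)$ and $Y=(Y_1,\dots,Y_5)$. It is $\theta$-separating with $\theta=2r^2d^2/m$. Since $\theta d=O(m^{-0.38})$, condition (2) holds.

*Encoding.* Let $H=\{0,\dots,d/2-1\}$, and pad the width so that coordinates are indexed by $H^5$. For a function $w$ on a power of $H$, let $\hat w$ be its interpolating polynomial with individual degrees below $|H|$. Regard $\lambda$ as the vector-valued map whose coordinates all equal $\lambda(w)$. Write each $\Psi\in\{\Lambda,\lambda,\pi\}$ as
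$$(\Psi w)(y)=\Psi_0(y)+\sum_{x\in H^5}\Psi_1(x,y)w(x).$$

A global label has 19 components: $g$, and $f_{\Psi,0},\dots,f_{\Psi,5}$ for each $\Psi$. Put $f_\Psi=f_{\Psi,5}+\hat\Psi_0(Y)$. Define $\mathcal V$ by the following conditions.

1. For each $j$, $\deg_{X_j}g<|H|$ and $g$ does not depend on $Y_j$.
2. $f_{\Psi,0}=\hat\Psi_1\,g$.
3. $f_{\Psi,j}=\sum_{x\in H}f_{\Psi,j-1}(X_j:=x)$ for $j=1,\dots,5$.
4. $f_\Lambda=0$.
5. $f_\lambda$ is the constant $0$ or $1$.

Conditions 1–3 say that $g=\hat w(X)$ for a unique $w$. They determine all other components, with individual degrees below $d$, and give $f_\Psi=\widehat{\Psi w}(Y)$. So $\mathcal V$ is in bijection with $E$. Let $\operatorname{enc}(w)$ consist of the restrictions of the corresponding global label to all planes.

*Allowed labels.* Each individual requirement in 1–4 is an equation $\Phi(f)=0$. Here $\Phi$ is affine, and $\Phi(f)$ is a polynomial with individual degrees below $2d$. The linear part of $\Phi$ commutes with multiplication by every variable except at most one. Call that variable the *direction* of the equation, choosing any variable if there is no exception.

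Suppose the direction is free in a plane $F$. Then the residue of $\Phi(f)$ modulo the eight $r$-th powers defining $F$ depends only on $f|_F$. Require this residue to vanish. On every plane, also require $f_\lambda$ to take a value in $\{0,1\}$ at one chosen point of that plane. The resulting sets $E_F$ have the form (5), and members of $\mathcal V$ are always allowed.

Suppose $\Phi(f)\ne0$ for some equation. Its direction is free in one fifth of the planes. By the Schwartz–Zippel bound, $\Phi(f)$ vanishes identically on at most a $16d/D\le1/2$ fraction of these. If instead 1–4 hold and 5 fails, then $f_\lambda$ is a constant that is forbidden on every plane. So every $f\notin\mathcal V$ is forbidden on at least a $1/10\ge40\theta$ fraction of the planes. Proposition 9 gives (G3) for the plane network, with $L=D^{O(1)}$.

*Fingerprints.* For $y\in U^5$, let $c_y(w)$ be the restriction of $\hat w$ to the point $y$ in the five-dimensional polynomial grid. Since $w\mapsto\hat w$ is injective, (3) gives (G1). We read $c_y(w)$ from $g$ on a plane that fixes $X=y$. We read $c_y(\pi w)$ from $f_\pi$ on a plane that fixes $Y=y$. In each case we evaluate the other five variables at a point of that plane, which is an affine operation. This gives (G2).

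A plane label has $19d^2r^8=O(m^{0.48})$ coordinates, which is at most $\lfloor\sqrt m\rfloor$. Line labels and fingerprints are no longer. All coefficients are computable by linear algebra. ∎

The second gadget family is used once, at constant width. It reduces the size of the label sets from $p^m$ to nearly $p$.

**Lemma 12.** Fix $m$ and a rational $\gamma\in(0,1)$. For all large $p$ there is a $p^\gamma$-gadget family for width $m$ whose label sets have size at most $p^{1+9\gamma}$. Each gadget can be listed explicitly in time polynomial in $p$.

*Proof.* *Encoding.* Write field elements in base $\lceil p^\gamma\rceil$, using a constant number of digits. Consider straight-line programs whose gates are arbitrary functions from two digits to one digit.

A program of constant size can check that its input represents an element $w\in E$, and can compute $\pi w$. Indeed, addition modulo $p$ uses digitwise addition, comparison and subtraction. Multiplication by a known field element is a sum modulo $p$ of values that each depend on one input digit. The shape of the program depends only on $m$ and $\gamma$.

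Introduce one variable for each wire, holding its digit, and one for each gate, holding its three digits. Let $\nu\ge3$ be the number of variables. Constraints on pairs of these variables express that the computation is correct and accepting. Their solutions are in bijection with $E$.

Choose a large constant $R$, after $\nu$. Take a prime $\ell\in[p^{1/R},4p^{1/R}]$, and put
$$r=R+2,\qquad d=r+\lceil4\gamma R\rceil,\qquad h=\lfloor\ell/\lceil\log_2\ell\rceil\rfloor.$$
For large $p$ we have $h^{r-1}>prd$. The $\nu$-dimensional additive grid is therefore $\theta$-separating with $\theta=2rhd/\ell$. This tends to zero as $p$ grows, and (2) holds.

Since $\ell^{d-r}\ge p^{4\gamma}$, a component $\beta_i$ can store three digits. Store the $i$-th variable in $\beta_i$, using one fixed encoding for all wires. Let $\mathcal V$ consist of the labels $(0;\beta)$ in which $\beta$ stores a correct accepting computation. Their restrictions to planes define $\operatorname{enc}$.

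*Allowed labels.* On a plane with free coordinates $i,i'$, require $\beta_i,\beta_{i'}$ to encode values that satisfy their constraints. If all fixed coordinates of the plane have the form $(j,\cdot)$ with the same $j$, also require that entry $j$ of the label's $\alpha$-component be zero. Members of $\mathcal V$ are always allowed.

A global label violating a pair constraint is forbidden on at least a $1/\binom\nu2$ fraction of the planes. Fixing a coordinate to $(j,\cdot)$ does not change $\alpha_j$. So a global label with $\alpha_j\ne0$ is forbidden on at least an $(r+2)^{-\nu}$ fraction of the planes. Both constants exceed $4\nu\theta$ for large $p$, so Proposition 9 gives (G3).

*Fingerprints.* Let $\beta_1(w),\dots,\beta_{\nu_0}(w)$ encode the digits of $w\in\mathbb F_p^m$. For $y\in U^{\nu_0}$, put $c_y(w)=\sum_iM_{y_i}\beta_i(w)$. This is the restriction of $(0;\beta(w))$ to a point of a $\nu_0$-dimensional additive grid, so (3) gives (G1).

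To read $c_y(w)$, take the point with values $y$ on the input wires and $*$ elsewhere. Choose a plane containing it and restrict to the point. To read $c_y(\pi w)$, do the same with the output wires. This gives (G2).

*Sizes.* We have $L\le|U|^{c}\le\ell^{2c}$, where $c$ depends only on $\nu$. A plane has at most $\ell^{r+1+2(d-r)}=O(p^{1+8\gamma+5/R})$ labels. Taking $R$ large, and then $p$ large, gives both bounds. ∎

## 7. Proof of Theorem 5

*The initial network.* Write $C$ with NAND gates. For a gate with inputs $x,y$ and output $z$, introduce a bit $u$ and the equation $x+y+2z-u=2$. Modulo any prime $p\ge5$, its $0/1$ solutions force $z=\operatorname{NAND}(x,y)$ and determine $u$. Add the equation that the output of $C$ is $1$.

This gives an affine system $\Lambda w=0$ in $n$ variables whose $0/1$ solutions are in bijection with the satisfying inputs. By padding, we may assume that $n$ is large and at least the size of $C$.

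Take vertices $1,\dots,n$ with label sets
$$E_i=\{w\in\mathbb F_p^n:\Lambda w=0,\ w_i\in\{0,1\}\}.$$
Link vertex $1$ to each other vertex by identity maps. A designated solution puts the same $0/1$ solution at every vertex.

This network is $2n$-sound. Given $z$, let $\mu$ be the part of $z_1$ supported on $0/1$ vectors. Every other label in $E_1$ is missing from some $E_i$, so $\|z_1-\mu\|\le\|\partial z\|$. Hence $\|z_i-\mu\|\le2\|\partial z\|$ for every $i$.

*Iteration.* Fix a small rational $\gamma>0$ and a large constant $m_*$. Choose a prime $p$ with $n^{1/\gamma}\le p\le4n^{1/\gamma}$, by trial division. Put $m_0=n$. While $m_i\ge m_*$, compose with the family of Lemma 11, obtaining a linear network of width $m_{i+1}=\lfloor\sqrt{m_i}\rfloor$. Let $r_i$ and $L_i$ be the parameters used in these steps. Then
$$\prod_im_i\le n^2\le p^{2\gamma},\qquad\sum_i\frac1{r_i}\le\sum_{j\ge0}m_*^{-2^j/100}\le\gamma,$$
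provided that $m_*$ is large enough. Thus $\prod_iL_i\le p^{O(\gamma)}$, with an absolute implied constant. Now compose once with the family of Lemma 12, for which $L=p^\gamma$.

By Lemma 10, step $i$ multiplies the number of links by at most $5L_i$. It multiplies the soundness constant by at most $17B_i^2L_i^3$, where $B_0\le n$ and $B_{i+1}\le4L_i$. So both quantities end at most $p^{O(\gamma)}$, again with an absolute implied constant. The final label sets have size at most $p^{1+9\gamma}$.

Every step takes time polynomial in $p$, and hence in the size of $C$. Rescaling $\gamma$ proves Theorem 5, and with it Theorems 1–4. ∎
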